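# Equilibrium perturbations for the two-dimensional asymmetric exclusion process at the viscous scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the asymmetric simple exclusion process on a two-dimensional torus of length $N$, with the asymmetry held fixed. Its Green–Kubo viscosity $D_N$ diverges like $(\log N)^{2/3+o(1)}$. We perturb the density $1/2$ by a profile of order $D_N/N$, speed up time by $N^2/D_N$, and prove that the perturbation follows the viscous Burgers equation for all times. This is the two-dimensional counterpart of the incompressible limit that Esposito, Marra and Yau obtained in dimensions $d\ge3$. The main step is a fluctuation–dissipation decomposition of the current in the critical dimension.

## 1 Introduction

The Euler equations derived from asymmetric particle systems contain no dissipation, and a central problem of the theory is to identify the viscous term that appears on longer time scales. For the asymmetric simple exclusion process (ASEP), the Euler limit is due to Rezakhanlou [15]. In dimensions $d\ge3$, Esposito, Marra and Yau [4] proved that a perturbation of equilibrium of order $N^{-1}$ follows the viscous Burgers equation on the time scale $N^2$. This is called the incompressible limit. It rests on a fluctuation–dissipation equation, whose coefficient is given by a convergent Green–Kubo integral, *cf.* [9, 11].

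In lower dimensions this integral diverges. For $d=2$, van Beijeren, Kutner and Spohn [2] predicted the rate $(\log t)^{2/3}$. Landim, Quastel, Salmhofer and Yau [10] proved the divergence, and Yau [21] proved the exponent. More recently, Cannizzaro, Moulard and Toninelli [3] obtained a superdiffusive central limit theorem for the two-dimensional stochastic Burgers equation, and Moulard [12] obtained a superdiffusive invariance principle for ASEP.

The nonlinear results in low dimensions avoid the divergent viscosity. Seppäläinen [17] and Tóth and Valkó [18] derived the inviscid Burgers equation in $d=1$. Xu and Zhao [19] derived it in $d\ge2$ for perturbations of order $N^{-\alpha}$ on the time scale $N^{1+\alpha}$, for $\alpha<1$ and up to the first shock. Zhao [22] treated zero-range profiles that are constant along the drift. Jara, Landim and Tsunoda [6] obtained a viscous equation by letting the asymmetry vanish with $N$. To our knowledge, the incompressible limit at fixed asymmetry has remained open in $d=2$. We prove it here for the model of [21].

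### 1.1 The viscous correction in two dimensions

We first explain the scaling heuristically. Let particles drift in the direction $e_1$, and let $m=2\varrho-1$, where $\varrho$ is the density. At length scale $N$ one expects
$$\partial_tm=\tfrac12\partial_1(m^2)+\tfrac12(1+D_N)\partial_1^2m+\tfrac12\partial_2^2m,$$
where $D_N$ is the Green–Kubo integral cut off at time $N^2$. The viscous term acts at time $N^2/D_N$, and it balances the nonlinear term when $m$ is of order $D_N/N$.

A perturbation of order $1/N$ has bounded relative entropy in $d=2$, so it cannot be separated from the equilibrium fluctuations. A perturbation of order $D_N/N$ on the square torus has entropy of order $D_N^2\to\infty$. The divergence of the viscosity thus makes a law of large numbers possible.

### 1.2 Equilibrium perturbation

Theorem 2.1 bounds the relative entropy in this scaling, and Theorem 2.2 gives the law of large numbers. We use Yau's method [20] with a corrected reference measure, as in [4, 5], together with the flows of Jara and Menezes [7].

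The new ingredient is the corrector of Proposition 3.1. The natural candidate is the resolvent $\chi=(\lambda-L^*)^{-1}w$ of the current $w$. It leaves the remainder $\lambda\chi$, whose squared $H_{-1}$ norm has to be $o(D_N)$. A weighted estimate in the spirit of Agmon [1] only leads to the bound $(\log N)^{1/2+o(1)}D_N$.

We therefore average the resolvents at $K$ well-separated scales. A Hardy inequality shows that their remainders are almost orthogonal, apart from one common mode. Up to a factor $(\log N)^{o(1)}$, the squared norm of the averaged remainder is at most
$$\frac{(\log N)^{1/2}D_N}{K}+K .$$
Since Yau's exponent $2/3$ exceeds $1/2$, we can choose $K$ to make this $o(D_N)$.

Section 2 states the results. Section 3 deduces them from Proposition 3.1, which is proved in Section 4. General tools are collected in the appendix.

## 2 Asymmetric simple exclusion process

Particles jump by $e_1$ at rate $1$ and by $\pm e_2$ at rate $1/2$, subject to exclusion. We describe the occupation numbers $\eta_x$ by the spins $\omega_x=2\eta_x-1$.

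For a bond $b=(x,y)$ with $y=x+e_i$, put $\delta_b\omega=\omega_x-\omega_y$. Let $F^b$ be the function $F$ evaluated after exchanging these two spins, and let $\nabla_bF=F^b-F$. The generator is
$$L=\sum_bc_b\nabla_b,\qquad c_b=\begin{cases}\frac12+\frac14\delta_b\omega,&b\text{ horizontal},\\ \frac12,&b\text{ vertical}.\end{cases}$$
The homogeneous Bernoulli measures are invariant. Let $\nu$ be the one with density $1/2$. The symbols $E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\nu$ and $L^2(\nu)$.

Write $L=S+A$ with $S=\frac12\sum_b\nabla_b$. The adjoint $L^*=S-A$ has the rates $c_b^*=1-c_b$. The Dirichlet form is
$$\mathcal D(F)=\langle F,-LF\rangle=\tfrac14\sum_b\|\nabla_bF\|^2,$$
and $\mathcal D_U$ denotes the same sum restricted to the bonds in $U$.

Let $w_x=\omega_x\omega_{x+e_1}$, so that $L\omega_x=\frac12\Delta\omega_x+\frac12(w_x-w_{x-e_1})$. For the process on $\mathbb Z^2$ started from $\nu$, define the Green–Kubo integral
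$$\mathsf D(\lambda)=\frac12\int_0^\infty e^{-\lambda t}\sum_{x\in\mathbb Z^2}\mathbb E_\nu[w_x(t)w_0(0)]\,dt .$$
We use the main theorem of [21] in the form
$$\mathsf D(\lambda)=|\log\lambda|^{2/3+o(1)}\qquad\text{as }\lambda\downarrow0. \tag{2.1}$$

Let $D_N$ be any sequence with $D_N/\mathsf D(N^{-2})\to1$. We run the process on the torus $\mathbb Z_N\times\mathbb Z_M$, where $M=M_N\le N$. The time scale, the amplitude and the entropy scale are
$$T_N=\frac{N^2}{D_N},\qquad \epsilon_N=\frac{D_N}N,\qquad I_N=\epsilon_N^2NM .$$
Assume that $\sigma=\lim T_N/M^2$ exists in $[0,\infty)$. The square torus gives $\sigma=0$, and $M\sim N/\sqrt{D_N}$ gives $\sigma=1$.

Given $u^{\rm ini}\in C^\infty(\mathbb T^2)$, let $u$ solve
$$\partial_tu=\tfrac12\partial_1(u^2)+\tfrac12\partial_1^2u+\tfrac\sigma2\partial_2^2u,\qquad u(0,\cdot)=u^{\rm ini}. \tag{2.2}$$
The solution is smooth for all times. For $\sigma=0$, this is a family of one-dimensional viscous Burgers equations depending smoothly on a parameter.

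Put $u_x=u(t,x_1/N,x_2/M)$, and let $\nu_{N,t}$ be the product measure under which $\omega_x$ has mean $\epsilon_Nu_x$. Let $\mu_{N,t}$ be the law at time $t$ of the process generated by $T_NL$. Denote the relative entropy by $H_N(t)=H(\mu_{N,t}|\nu_{N,t})$.

**Theorem 2.1.** *If $H_N(0)=o(I_N)$, then $\sup_{t\le t_0}H_N(t)=o(I_N)$ for every $t_0>0$.*

**Theorem 2.2.** *Under the same assumption, for every $t\ge0$, $\varphi\in C(\mathbb T^2)$ and $\delta>0$,*
$$\lim_{N\to\infty}\mu_{N,t}\bigg\{\bigg|\frac1{\epsilon_NNM}\sum_x(2\eta_x-1)\,\varphi\Big(\frac{x_1}N,\frac{x_2}M\Big)-\int_{\mathbb T^2}u(t,\cdot)\varphi\bigg|>\delta\bigg\}=0 .$$

**Remark 2.3.** The symmetric part of the dynamics contributes only a fraction $1/D_N$ of the horizontal viscosity. The term $\frac12\partial_1^2u$ in (2.2) is thus produced by the asymmetry. We treat only the density $1/2$ and the above rates, which is the setting of (2.1).

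## 3 Relative entropy for the exclusion process

We drop the index $N$ and put $n=\log N$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $N$ and of $t\le t_0$. Distances are taken in the supremum norm. Note that
$$D=n^{2/3+o(1)},\qquad D^{3/2}\lesssim I\le D^2,\qquad NM=TI/D. \tag{3.1}$$

Let $\Lambda\in[n^4,2n^4)$ be a power of two, $K=\lfloor n^{7/12}\rfloor$ and $\gamma=\Lambda^K$. Thus $\gamma$ exceeds every power of $n$, while $\log\gamma=n^{7/12+o(1)}$. Let $\ell_0\in[N\gamma^{-5},2N\gamma^{-5})$ be a power of two, and set
$$\ell_j=\Lambda^j\ell_0,\qquad s_j=n^4\ell_j\quad(1\le j\le K),\qquad R=\gamma\ell_K\asymp N\gamma^{-3}.$$

A number is *negligible* if it is $O(e^{-cn^3})$ for some $c>0$. A function is negligible if its $L^2(\nu)$ norm is. We write $F=O^*(a)$ if $|F|\le N^C$ and $\nu(|F|>a)$ is negligible. By Lemma A.3(i) with $p\asymp n^3$, the polynomials $F$ of degree at most two that appear below are $O^*(n^C\|F\|)$.

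For a power of two $s$, let $\omega_x^s$ be the average of $\omega_{x+z}$ over $z\in\Box_s=\{1,\dots,s\}\times\{0,\dots,s-1\}$. In particular $w_x=\omega_x\omega_x^1$. The proof of the following result is postponed to Section 4.

**Proposition 3.1** (Fluctuation–dissipation decomposition). *There is a number $\bar D=(1+o(1))D$ with the following property. Let $Q$ be a square with side in $[R/2,R]$, and let $\hat Q$ be its $5R$-neighbourhood. There is a function $\Psi_Q$ of the spins within distance $s_K$ of $Q$ such that, with $G_Q=L^*\Psi_Q+\sum_{x\in Q}w_x$,*
$$|\Psi_Q|\le n^CR\ell_K,\qquad \mathcal D(\Psi_Q)\le(2+o(1))D|Q|,\qquad G_Q=O^*(n^C\gamma^2), \tag{3.2}$$
$$G_Q=\sum_{x\in Q}\big\{\omega_x\omega_x^R-\bar D(\omega_{x+e_1}-\omega_x)\big\}+\sum_{b\subset\hat Q}\varphi_b\,\delta_b\omega+\mathcal R_Q. \tag{3.3}$$
*Here the $\varphi_b$ are constants with $\sum_b\varphi_b^2\le R^2$, and $\mathcal R_Q=O^*(n^C\gamma^2)$. For every function $v$ of the spins in $\hat Q$,*
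$$|\langle\mathcal R_Q,v\rangle|\lesssim n^{3/10}R\,\big(\mathcal D_{\hat Q}(v)+R^{-2}\|v\|^2\big)^{1/2}. \tag{3.4}$$

Let $f=f_t=d\mu_{N,t}/d\nu$, $E_f[F]=E[fF]$, $H(f)=E[f\log f]$ and $\mathfrak d=\mathcal D(\sqrt f)$. We first assume that
$$f_0\le e^{C_0I} \tag{3.5}$$
for some constant $C_0$. This assumption is removed in Section 3.2. The bound holds at all later times, so negligible terms remain negligible under $E_f$. Lemma A.1 with $X=0$ gives
$$H(f_t)\lesssim I,\qquad T\int_0^{t_0}\mathfrak d\,dt\lesssim I. \tag{3.6}$$
By Pinsker's inequality and the superadditivity of entropy,
$$\sum_x(E_f\,\omega_x)^2+\sum_x\big(E_f[\omega_x\omega_{x+e_2}]\big)^2\lesssim I. \tag{3.7}$$

Let $\theta_x=\operatorname{artanh}(\epsilon u_x)$ and $Y=\sum_x\theta_x\omega_x$, so that $\nu_{N,t}\propto e^Y\nu$. Write $\nabla_i\theta_x=\theta_{x+e_i}-\theta_x$, and let $\Delta_i$ be the second difference in the direction $e_i$. Then
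$$|\nabla_1\theta|\lesssim1/T,\qquad \sum_x\big\{D(\nabla_1\theta_x)^2+(\nabla_2\theta_x)^2\big\}\lesssim I/T. \tag{3.8}$$

Tile the torus by squares of side $R$, leaving over two strips of width less than $R$. Remove a border of width $\lceil2s_K\rceil$ from each tile and call the remaining square $Q$. There are $O(\gamma^6)$ such squares.

Let $\beta_Q$ be the value of $\nabla_1\theta$ at a fixed site of $Q$, and define
$$Z_Q=\tfrac12\beta_Q\Psi_Q,\qquad X=Y+\sum_Q\log(1+Z_Q).$$
By (3.2), both $|Z_Q|$ and $|\partial_tZ_Q|$ are at most $\mathsf z:=n^C\gamma^{-7}$. Hence $X-Y$ and its time derivative are uniformly $o(1)$.

We have $H_N(t)=H(f)-E_fY+\sum_x\log\cosh\theta_x$. With $\xi_x=\omega_x-\epsilon u_x$, Lemma A.1 gives
$$\frac1T\frac d{dt}\big\{H_N-E_f[X-Y]\big\}\le-\mathcal J+E_f\Big[e^{-X}L^*e^X-\frac1T\sum_x\partial_t\theta_x\,\xi_x\Big]+o(I/T), \tag{3.9}$$
where $\mathcal J=E\sum_bc_be^X\big(\nabla_b\sqrt{fe^{-X}}\big)^2$. We measure all errors against
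$$\mathfrak e=I/T+\mathfrak d+\mathcal J .$$

Observe that $e^{X/2}\nabla_b\sqrt{fe^{-X}}=\nabla_b\sqrt f+\sqrt{f^b}\,(e^{-\nabla_bX/2}-1)$. Also $\nabla_bX=o(1)$ and $c_b+c_b^b=1$. It follows that $E_f\sum_b(\nabla_bX)^2\lesssim\mathcal J+\mathfrak d$. No bond touches the supports of two different $Z_Q$, so (3.8) yields
$$\sum_QE_f\sum_b(\nabla_bZ_Q)^2\lesssim\mathfrak e. \tag{3.10}$$
The same separation of supports gives, with $\zeta_Q=Z_Q/(1+Z_Q)$, the identity
$$e^{-X}L^*e^X=e^{-Y}L^*e^Y+\sum_QL^*Z_Q-\sum_Q\zeta_QL^*Z_Q+\mathcal C, \tag{3.11}$$
where
$$\mathcal C=\sum_Q\sum_bc_b^*\,(e^{\nabla_bY}-1)\frac{\nabla_bZ_Q}{1+Z_Q}.$$

For $b=(x,x+e_i)$ we have $\nabla_bY=\nabla_i\theta_x\,\delta_b\omega$. Taylor's formula, (3.7) and (3.8) therefore give
$$E_f[e^{-Y}L^*e^Y]=\frac12E_f\sum_x\big\{\Delta_2\theta_x\,\omega_x+\nabla_1\theta_x\,w_x\big\}+\frac12\sum_x(\nabla_2\theta_x)^2+o(I/T). \tag{3.12}$$

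### 3.1 Estimates of the corrector terms

Let $f_Q$ be the conditional expectation of $f$ given the spins in $\hat Q$. Put $I_Q=H(f_Q)$ and $\mathfrak d_Q=\mathcal D_{\hat Q}(\sqrt{f_Q})$. The squares $\hat Q$ have bounded overlap. Superadditivity of entropy, convexity of the Dirichlet form and the Hellinger bound give
$$\sum_QI_Q\lesssim I,\qquad\sum_Q\mathfrak d_Q\lesssim\mathfrak d,\qquad\|\sqrt{f_Q}-1\|^2\le I_Q .$$
Let $R'$ be a power of two with $R'^2\asymp T/\sqrt D$. Then $R\ll R'\ll M$.

**Lemma 3.2.** *We have*
$$E_f\Big[\frac12\sum_x\nabla_1\theta_x\,w_x+\sum_QL^*Z_Q\Big]=\frac12E_f\sum_x\big\{\nabla_1\theta_x\,\omega_x\omega_x^{R'}+D\,\Delta_1\theta_x\,\omega_x\big\}+o(\mathfrak e).$$

*Proof.* We begin with the remainder. By (3.3), $\mathcal R_Q$ has mean zero under every homogeneous Bernoulli measure. Hence its conditional expectation given the number of particles in $\hat Q$ vanishes.

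Write $\sqrt{f_Q}=m+v$, where $m$ is the conditional expectation of $\sqrt{f_Q}$ given this number. The spectral gap of symmetric exclusion [14] says that $\|v\|^2\lesssim R^2\mathfrak d_Q$. Since $E[m^2\mathcal R_Q]=0$,
$$E_f\mathcal R_Q=2\langle\mathcal R_Q,v\rangle+E\big[(m+\sqrt{f_Q}-2)\,v\,\mathcal R_Q\big].$$
By Proposition 3.1, up to a negligible term,
$$|E_f\mathcal R_Q|\lesssim\big(n^{3/10}+n^C\gamma^2\sqrt{I_Q}\big)R\sqrt{\mathfrak d_Q}.$$
Summing over $Q$ and using (3.1),
$$\sum_Q|\beta_Q|\,|E_f\mathcal R_Q|\lesssim\Big(\frac{n^{3/10}}{\sqrt D}+\frac{n^C}\gamma\Big)\sqrt{\mathfrak dI/T}=o(\mathfrak e).$$
By (A.2), the terms containing $\varphi_b$ contribute $O(T^{-1}\sqrt{NM\mathfrak d})=o(\mathfrak e)$.

Let $\beta_x=\beta_Q$ for $x\in Q$, and $\beta_x=0$ outside the squares. The difference $\beta'=\nabla_1\theta-\beta$ satisfies $|\beta'|\lesssim1/T$ and $\|\beta'\|_2^2\le n^C\gamma^{-1}NM/T^2$. What remains of the left side of the lemma is
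$$\frac12E_f\sum_x\big\{\beta'_xw_x+\beta_x\omega_x\omega_x^R-\bar D\beta_x(\omega_{x+e_1}-\omega_x)\big\}.$$
By (A.3), replacing both $w_x$ and $\omega_x\omega_x^R$ by $\omega_x\omega_x^{R'}$ costs at most
$$C\Big(\frac{n^C}\gamma+\frac{\log\gamma}D+\frac{R'^2}T\Big)^{1/2}\sqrt{\mathfrak dI/T}=o(\mathfrak e).$$
In the last term, (A.2) allows us to replace $\beta$ by $\nabla_1\theta$ at the cost $CD\|\beta'\|_2\sqrt{\mathfrak d}=o(\mathfrak e)$. We then sum by parts, and replace $\bar D$ by $D$ using (3.7). ∎

**Lemma 3.3.** *We have*
$$-\sum_QE_f[\zeta_QL^*Z_Q]\le\frac D2\sum_x(\nabla_1\theta_x)^2+o(\mathfrak e).$$

*Proof.* Write $f_Q=1+(f_Q-1)$. Let $F$ be a primitive of $z/(1+z)$. Since $E[L^*F(Z_Q)]=0$,
$$-E[\zeta_QL^*Z_Q]=E\sum_bc_b^*\big\{\nabla_bF(Z_Q)-F'(Z_Q)\nabla_bZ_Q\big\}\le(1+o(1))\mathcal D(Z_Q).$$
By (3.2), the sum over $Q$ is bounded by the main term of the lemma plus $o(I/T)$.

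It remains to bound the contribution of $f_Q-1$. By Lemma A.2,
$$-L^*\Psi_Q=\sum_{b\subset\hat Q}h_b\,\delta_b\omega+\tilde G,\qquad \sum_bh_b^2=O^*(n^CR^2),$$
where $\tilde G=\sum_{x\in Q}\omega_x\omega_x^R-G_Q=O^*(n^C\gamma^2)$. For the first sum we use (A.1) and
$$\nabla_b\big((f_Q-1)\zeta_Q\big)=(f_Q-1)\nabla_b\zeta_Q+\zeta_Q^b\,\nabla_bf_Q .$$
Factor $f_Q-1=(\sqrt{f_Q}-1)(\sqrt{f_Q}+1)$ and apply the Cauchy–Schwarz inequality. Up to a negligible term, $|E[(f_Q-1)\zeta_QL^*\Psi_Q]|$ is at most
$$n^C\Big\{\gamma^2\mathsf z\sqrt{I_Q}+R\sqrt{I_Q}\Big(E\Big[(f_Q+1)\sum_b(\nabla_bZ_Q)^2\Big]\Big)^{1/2}+\mathsf zR\sqrt{\mathfrak d_Q}\Big\}.$$
Multiply by $|\beta_Q|$ and sum over $Q$. By (3.10) and $\sum_Q\mathcal D(Z_Q)\lesssim I/T$, the result is at most
$$\frac{n^C}T\big\{\gamma^5\mathsf z\sqrt I+R\sqrt{I\mathfrak e}+\mathsf zN\sqrt{\mathfrak d}\big\}=o(\mathfrak e).\qquad∎$$

**Lemma 3.4.** *We have $E_f\,\mathcal C=o(\mathfrak e)$.*

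*Proof.* Let $\tilde\beta_Q=O(n^C/T)$ be the value of $\nabla_2\theta$ at a fixed site of $Q$. By (3.8), (3.10) and the Cauchy–Schwarz inequality, we may drop the horizontal bonds, linearize and freeze the coefficients:
$$E_f\,\mathcal C=\frac12\sum_Q\tilde\beta_Q\sum_{b\text{ vertical}}a_bE_f[\delta_b\omega\,\nabla_bZ_Q]+o(\mathfrak e).$$
Here $a_b$ is a cutoff supported in $\hat Q$, with Lipschitz constant $O(1/R)$, equal to one on the bonds that touch the support of $Z_Q$. A change of variables gives
$$E_f[\delta_b\omega\,\nabla_bZ_Q]=-2E_f[Z_Q\,\delta_b\omega]-E[Z_Q\,\delta_b\omega\,\nabla_bf_Q].$$
After summation by parts, $\sum_ba_b\delta_b\omega$ has bounded $L^2$ norm, so it is $O^*(n^C)$. The sum over $Q$ is therefore at most $n^CT^{-1}\mathsf z(\gamma^6+N\sqrt{\mathfrak d})=o(\mathfrak e)$. ∎

### 3.2 Proofs of Theorems 2.1 and 2.2

*Proof of Theorem 2.1.* By (3.11), (3.12) and Lemmas 3.2–3.4, $E_f[e^{-X}L^*e^X]$ is at most
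$$\frac12E_f\sum_x\Big\{(D\Delta_1+\Delta_2)\theta_x\,\omega_x+\nabla_1\theta_x\,\omega_x\omega_x^{R'}+D(\nabla_1\theta_x)^2+(\nabla_2\theta_x)^2\Big\}+o(\mathfrak e).$$
Insert this into (3.9) and substitute $\omega=\epsilon u+\xi$. The terms without $\xi$ add up to
$$\frac I{2T}\Big[\int_{\mathbb T^2}\big\{u(\partial_1^2+\sigma\partial_2^2)u+u^2\partial_1u+(\partial_1u)^2+\sigma(\partial_2u)^2\big\}+o(1)\Big]=o(I/T).$$
In the linear terms, the coefficient of $\xi_x$ is
$$\frac\epsilon T\Big\{\tfrac12\partial_1^2u+\tfrac\sigma2\partial_2^2u+u\,\partial_1u-\partial_tu+o(1)\Big\}.$$
By (2.2) and (3.7), these terms also contribute $o(I/T)$.

The quadratic form $\sum_x\nabla_1\theta_x\,\xi_x\xi_x^{R'}$ has zero diagonal, operator norm $O(1/T)$ and squared Hilbert–Schmidt norm $O(NM/(TR')^2)$. Since $NM/R'^2=o(I)$, Lemma A.3(ii) bounds its expectation by $CH_N/T+o(I/T)$.

The part $o(\mathcal J)$ of the error is absorbed by $-\mathcal J$. We obtain
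$$\frac d{dt}\big\{H_N-E_f[X-Y]\big\}\le CH_N+o(I+T\mathfrak d).$$
Now (3.6) and Grönwall's inequality prove the theorem under (3.5).

It remains to remove (3.5). If $\nu_1,\nu_2$ are any two of the measures $\nu$ and $\nu_{N,t}$, the entropy inequality gives
$$H(\mu|\nu_1)\le2H(\mu|\nu_2)+\log\int\frac{d\nu_2}{d\nu_1}\,d\nu_2\le2H(\mu|\nu_2)+CI. \tag{3.13}$$
Let $\mathcal A=\{f_0>e^{C_1I}\}$. By the Markov and Cauchy–Schwarz inequalities, $\nu_{N,0}(\mathcal A)\le e^{-I}$ if $C_1$ is large. Hence $p:=\mu_{N,0}(\mathcal A)\le(H_N(0)+\log2)/I\to0$.

Write $\mu_{N,0}=(1-p)\mu'+p\mu''$ by conditioning on $\mathcal A^c$ and on $\mathcal A$. Then
$$(1-p)H(\mu'|\nu_{N,0})+pH(\mu''|\nu_{N,0})\le H_N(0)+\log2=o(I).$$
The first part of the proof applies to $\mu'$. Entropy with respect to $\nu$ decreases in time, so two applications of (3.13) give
$$pH(\mu_t''|\nu_{N,t})\le4pH(\mu''|\nu_{N,0})+CpI=o(I).$$
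We conclude by the convexity of relative entropy. ∎

*Proof of Theorem 2.2.* By Hoeffding's inequality, the event has $\nu_{N,t}$-probability at most $e^{-cI}$ for large $N$. By the entropy inequality, its $\mu_{N,t}$-probability is at most $(H_N(t)+\log2)/(cI)\to0$. ∎

## 4 The fluctuation–dissipation decomposition

In this section we work on $\mathbb Z^2$. Expand functions as $v=\sum_Bv(B)\prod_{x\in B}\omega_x$, where $B$ runs over finite sets, and abbreviate $B\cup\{x\}$ to $Bx$. As in [10], evaluating the generator on monomials gives
$$\langle g,-Sv\rangle=\frac12\sum_{(x,y)}\ \sum_{B\not\ni x,y}[g(Bx)-g(By)]\,[v(Bx)-v(By)], \tag{4.1}$$
$$\langle g,Av\rangle=\frac12\sum_{y=x+e_1}\ \sum_{B\not\ni x,y}\Big\{g(Bxy)[v(Bx)-v(By)]-v(Bxy)[g(Bx)-g(By)]\Big\}. \tag{4.2}$$

Let $\operatorname{rad}_iB=\max_{x\in B}|x_i|$ and $\operatorname{rad}B=\max_i\operatorname{rad}_iB$. Let $\operatorname{wid}_iB=\max_{x,y\in B}|x_i-y_i|$. Order $\mathbb Z^2$ lexicographically, and let $\mathcal B$ be the family of finite sets whose smallest point is $0$.

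The periodization $\bar v(B)=\sum_xv(B+x)$ is determined by its values on $\mathcal B$. For translation invariant functions we put $\langle\!\langle g,v\rangle\!\rangle=\sum_{B\in\mathcal B}g(B)v(B)$, and $\|\cdot\|$ denotes the corresponding norm. Formulas (4.1) and (4.2) hold for this product, with the sums taken modulo translations.

### 4.1 Estimates of the resolvent

Let $\ell\le N$ be a power of two, $\lambda=\ell^{-2}$ and $\chi=(\lambda-L^*)^{-1}w_0$. Then $|\chi|\le\ell^2$. By the graphical construction, the dependence of $\chi$ on the spins outside $[-s,s]^2$ decays exponentially in $s$ in the supremum norm, at a rate depending on $\lambda$. This makes all the sums below absolutely convergent.

Let $\mathbf 1_k$ be the indicator function of the sets with $k$ points. For $g=\mathbf 1_1$ and $g=\mathbf 1_2$, the periodized forms (4.1) and (4.2) vanish term by term. Together with the definition of $\mathsf D$, this gives
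$$\bar\chi(\{0\})=0,\qquad\lambda\langle\!\langle\mathbf 1_2,\bar\chi\rangle\!\rangle=1,\qquad\bar\chi(\{0,e_1\})=2\mathsf D(\lambda). \tag{4.3}$$

**Lemma 4.1** (Locality). *There is $c>0$ such that*
$$\sum_B\exp\Big\{\frac{c\operatorname{rad}B}{\ell\sqrt n}\Big\}\chi(B)^2\lesssim\ell^4,\qquad \lambda\sum_{B\in\mathcal B}\exp\Big\{\frac{c\operatorname{wid}_1B}{\ell\sqrt n}+\frac{c\operatorname{wid}_2B}\ell\Big\}\bar\chi(B)^2\lesssim\mathsf D(\lambda).$$

*Proof.* Let $(v,\mathsf s_i)$ be either $(\chi,\operatorname{rad}_i)$ or $(\bar\chi,\operatorname{wid}_i)$. In the second case, all sums are taken modulo translations. For a large constant $\Theta_0$, put
$$k_1=c\sqrt{\lambda/n},\qquad k_2=c\sqrt\lambda,\qquad \Theta=\min\{\Theta_0,\,e^{k_1\mathsf s_1+k_2\mathsf s_2}\}.$$
Let $\mathcal N=\sum_B\Theta v^2$. Let $\mathcal E$ be the right side of (4.1) for $g=v$, with the weight $\frac12(\Theta(Bx)+\Theta(By))$ inserted.

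Call a triple $(B,x,y)$ *extremal* if $y=x+e$ for a unit vector $e$, $x\notin B$, and $y\cdot e>z\cdot e$ for all $z\in B$. The sets $Bx$, $By$ and $Bxy$ have the same bounding rectangle unless $(B,x,y)$ or $(B,y,x)$ is extremal. In that case their weights differ by a factor $1+O(k_i)$, where $e=\pm e_i$.

An extremal triple is determined by $By$ and $e$. Summing over extremal triples, we get
$$\sum\Theta\,[v(Bx)-v(By)]^2\lesssim\mathcal E,\qquad\sum\Theta\,[v(Bx)^2+v(By)^2]\lesssim\mathcal N+\mathcal E. \tag{4.4}$$
We claim that also
$$\sum\Theta\,v(Bxy)^2\lesssim n\mathcal E+\lambda\mathcal N. \tag{4.5}$$

By symmetry, take $e=e_1$. Two nearest-neighbour moves lead from $Bxy$ through $B\cup\{x,y+e_1\}$ to $B\cup\{y,y+e_1\}$. Apply (A.4) with $s=\ell$ to the function $z\mapsto v(B\cup\{y,y+z\})$ on $\Box_\ell$. Every set used has weight at least a constant times $\Theta(Bxy)$. Its two rightmost points determine the triple up to a bounded number of choices. Hence each set and each move is counted a bounded number of times, which proves (4.5).

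By (4.2), $\langle\Theta v,Av\rangle$ equals
$$\frac12\sum v(Bxy)\Big\{v(Bx)[\Theta(Bxy)-\Theta(Bx)]-v(By)[\Theta(Bxy)-\Theta(By)]\Big\}.$$
Only horizontal extremal triples contribute. From this formula, (4.1), (4.4) and (4.5),
$$\big|\langle\Theta v,-L^*v\rangle-\mathcal E\big|\lesssim\sqrt{\mathcal N+\mathcal E}\,\Big(k_2\sqrt{\mathcal E}+k_1\sqrt{n\mathcal E+\lambda\mathcal N}\Big)\lesssim c\,(\lambda\mathcal N+\mathcal E).$$
For small $c$ it follows that
$$\lambda\mathcal N\le2\langle\Theta v,(\lambda-L^*)v\rangle\lesssim|v(\{0,e_1\})| .$$
Let $\Theta_0\to\infty$, and use $|\chi|\le\ell^2$ or (4.3), respectively. ∎

For a finitely supported sequence $a$, write $F^a=\sum_xa_x\tau_xF$, where $\tau_x$ is the shift.

**Lemma 4.2** (Moments). *For even $p\ge2$,*
$$\|\chi^a\|_p\lesssim p^2\ell\sqrt n\,\|a\|_2,\qquad\mathcal D(\chi^a)\lesssim n\|a\|_2^2 .$$

*Proof.* Put $F=\chi^a$ and $m_b=\max(|F|,|F^b|)$. Taylor's formula gives
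$$p^{-1}\nabla_b(F^p)-F^{p-1}\nabla_bF\ge cp^{-1}m_b^{p-2}(\nabla_bF)^2 .$$
Multiply the resolvent equation by $F^{p-1}$ and use $E[L^*F^p]=0$. This yields
$$\lambda E[F^p]+\frac c{2p}E\sum_bm_b^{p-2}(\nabla_bF)^2\le E\Big[F^{p-1}\sum_xa_xw_x\Big].$$

By Lemma A.2, $\sum_xa_xw_x=\sum_xa_x\omega_x\omega_x^\ell+\sum_bh_b\delta_b\omega$. By Lemma A.3(i), the first sum has $L^p$ norm at most $p\|a\|_2/\ell$, and $\|\sum_bh_b^2\|_{p/2}\lesssim pn\|a\|_2^2$. By (A.1) and Young's inequality, the second sum contributes at most
$$\frac c{4p}E\sum_bm_b^{p-2}(\nabla_bF)^2+Cp^3E\Big[F^{p-2}\sum_bh_b^2\Big].$$
Hölder's inequality now gives
$$\lambda\|F\|_p^2\lesssim p^4n\|a\|_2^2+p\ell^{-1}\|a\|_2\|F\|_p,$$
which is the first bound. Keeping the gradient term for $p=2$ gives the second. ∎

Let $\chi_j$ be the resolvent with $\lambda_j=\ell_j^{-2}$, and let $\psi_j$ be its conditional expectation given the spins in $[-s_j,s_j]^2$. By Lemma 4.1, $\chi_j-\psi_j$ is negligible. So is $\bar\chi_j-\bar\psi_j$, because periodization increases the norm of the coefficients with radius $s$ by a factor at most $2s+1$.

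The local function $(\lambda_j-L^*)\psi_j-w_0$ is negligible as well. Indeed, its product with a function $g$ of the same spins is $\langle(\lambda_j-L)g,\psi_j-\chi_j\rangle$, and $\|(\lambda_j-L)g\|\le N^C\|g\|$. We may therefore use the resolvent equation, (4.3) and the unweighted $L^2$ and Dirichlet bounds above for $\psi_j$, with negligible errors.

### 4.2 Averaging over scales

Let $\mathcal B_2$ consist of the sets in $\mathcal B$ with at least two points. Two of them are *adjacent* if they differ by moving one point to a neighbouring site. For a function $v$ on $\mathcal B_2$ and $R\le\varrho\le N$, define
$$\|v\|_{*,\varrho}^2=\sum_{B,B'\text{ adjacent}}[v(B)-v(B')]^2+\varrho^{-2}\sum_Bv(B)^2,$$
where all sets have radius at most $4\varrho$. Put $g_j=\lambda_j\bar\psi_j$ on $\mathcal B_2$.

**Proposition 4.3.** *For $R\le\varrho\le N$,*
$$\Big|\frac1K\sum_{j=1}^K\langle\!\langle g_j,v\rangle\!\rangle\Big|\lesssim n^{3/10}\|v\|_{*,\varrho}.$$

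*Proof.* Normalize $\|v\|_{*,\varrho}=1$.

*Step 1: a Hardy inequality.* We show that
$$\sum_{\#B\ge3,\ \operatorname{rad}B\le\varrho/2}\frac{v(B)^2}{(\operatorname{rad}B)^2}\lesssim1. \tag{4.6}$$
Let $z_0<z<z'$ be the last three points of $B$. Fix $B\setminus\{z,z'\}$ and regard $v$ as a function of $(z-z_0,z'-z)\in\mathbb H^2$, where $\mathbb H=\{x\in\mathbb Z^2:x>0\}$.

A unit step in the second variable is a move of $z'$. A unit step in the first consists of a move of $z$ and a move of $z'$, made in an order that avoids a collision. Each move is used a bounded number of times. Since $|(z-z_0,z'-z)|\le2\operatorname{rad}B$, (4.6) follows from (A.7) by summing over the fixed points.

The two-point sets are indexed by $\mathbb H$. Let $c(\rho)$ be the mean of $v$ over those with radius in $(\rho/2,\rho]$. By (A.5), (A.6) and (4.6), for $8\le\rho\le\varrho/2$,
$$c(\rho)^2\lesssim\log(2\varrho/\rho),\qquad\sum_{\operatorname{rad}B\le\rho}v(B)^2\lesssim n\rho^2. \tag{4.7}$$

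*Step 2: removing the common mode.* Put
$$r_j=\ell_j\sqrt n\log^2n,\qquad r_j'=\ell_j\log^2n,\qquad c_j=c(3r_j),\qquad v_j=v-c_j\mathbf 1_2 .$$
By (4.3) and (4.7), up to a negligible term,
$$\langle\!\langle g_j,v\rangle\!\rangle=c_j+\langle\!\langle g_j,v_j\rangle\!\rangle,\qquad|c_j|\lesssim\sqrt{\log\gamma}=n^{7/24+o(1)}. \tag{4.8}$$
The second bound in (4.7) also holds for $v_j$. Lemma 4.1 and (2.1) give $\|g_j\|\le\ell_j^{-1}n^{1/3+o(1)}$. Let
$$\Omega_j=\{B\in\mathcal B_2:\ \operatorname{rad}B>\ell_j/n^2,\ \operatorname{rad}_1B\le r_j,\ \operatorname{rad}_2B\le r_j'\}.$$

By (4.7), the sets with radius at most $\ell_j/n^2$ contribute $O(\|g_j\|\,\ell_jn^{-3/2})=o(1)$ to $\langle\!\langle g_j,v_j\rangle\!\rangle$. On the other sets outside $\Omega_j$, Lemma 4.1 improves the bound on the norm of $g_j$ by a factor $e^{-c'\log^2n}$. Since $g_j$ vanishes beyond radius $2s_j$, these sets also contribute $o(1)$.

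*Step 3: almost orthogonality.* The shells
$$\mathcal S_j=\{B\in\mathcal B_2:\ \ell_j/n^2<\operatorname{rad}B\le3r_j\}$$
are disjoint. Let $d_j$ be the sum of $[v(B)-v(B')]^2$ over adjacent sets in $\mathcal S_j$, and put $e_j=d_j+r_j^{-2}\sum_{\mathcal S_j}v_j^2$. Using (A.5) for the two-point sets and (4.6) for the others, we find $\sum_je_j\lesssim1$.

Given $B\in\Omega_j$, move its last point one step to the right. Then move it vertically, away from the horizontal axis, by a number of steps chosen uniformly between $1$ and $r_j$. The path meets no other point of $B$ and stays in $\mathcal S_j$. Each set and each move on such a path arises from $O(r_j')$ starting sets. By the Cauchy–Schwarz inequality along the paths,
$$\sum_{\Omega_j}v_j^2\lesssim r_jr_j'\,d_j+\frac{r_j'}{r_j}\sum_{\mathcal S_j}v_j^2=r_jr_j'\,e_j .$$
The total contribution of the sets $\Omega_j$ is therefore at most
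$$\frac CK\sum_j\|g_j\|\sqrt{r_jr_j'e_j}\le\frac{n^{1/3+1/4+o(1)}}{\sqrt K}=n^{7/24+o(1)}.$$
Since $7/24<3/10$, this and (4.8) prove the proposition. ∎

**Corollary 4.4.** *The average $\bar D=K^{-1}\sum_j\mathsf D(\lambda_j)$ satisfies $\bar D=(1+o(1))D$.*

*Proof.* Let $\lambda=N^{-2}$, and let $v$ be the periodization of $(\lambda-L)^{-1}w_0$. Testing its equation against $v$ gives $\lambda\|v\|^2+\|v\|_{*,N}^2\lesssim\mathsf D(\lambda)$. Testing the equation of $\bar\chi_j$ against $v$ gives
$$2\mathsf D(\lambda)-2\mathsf D(\lambda_j)=(\lambda_j-\lambda)\langle\!\langle\bar\chi_j,v\rangle\!\rangle .$$
Here $\lambda|\langle\!\langle\bar\chi_j,v\rangle\!\rangle|\le n^C\ell_j/N=o(1)$. Averaging over $j$ and applying Proposition 4.3,
$$|\mathsf D(\lambda)-\bar D|\le n^{3/10+1/3+o(1)}=o(D).\qquad∎$$

### 4.3 Proof of Proposition 3.1

Let $a=\mathbf 1_Q$ and $\Psi^0=K^{-1}\sum_j\psi_j^a$. Lemma 4.2 with $p=2\lfloor n^3\rfloor$ and Markov's inequality give $\psi_j^a=O^*(n^7\ell_jR)$. Define
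$$\Psi_Q=\Psi^0\,\mathbf 1\{|\Psi^0|\le n^7\ell_KR\}.$$
The difference $\Psi_Q-\Psi^0$ is local and negligible. Hence, up to a negligible function,
$$G_Q=\frac1K\sum_j\lambda_j\psi_j^a. \tag{4.9}$$
This proves the first and third bounds in (3.2).

*The boundary layer.* Let $\partial_j$ be the set of sites within distance $s_j$ of both $Q$ and its complement. If the smallest point $x$ of a set $B$ is not in $\partial_j$, then
$$\psi_j^a(B)=a_x\bar\psi_j(B). \tag{4.10}$$
If $x$ is within distance one of $\partial_j$, then $\psi_j^a(B)=\psi_j^{a'}(B)$, where $a'$ is the restriction of $a$ to the $(s_j+1)$-neighbourhood of $\partial_j$. By Lemma 4.2,
$$\lambda_j\|\psi_j^{a'}\|^2+\mathcal D(\psi_j^{a'})\lesssim nRs_j. \tag{4.11}$$

The proof of (4.5) applies to any local function, and we use it with $\Theta=1$ and $B=\emptyset$. Together with (4.3), (4.10) and (4.11), it gives
$$\sum_{(x,y)}\big[\psi_j^a(\{x\})-\psi_j^a(\{y\})\big]^2+\sum_x\big[\psi_j^a(\{x,x+e_1\})-2\mathsf D(\lambda_j)a_x\big]^2\lesssim n^2Rs_j=o(R^2). \tag{4.12}$$
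By the resolvent equation and (4.12),
$$\mathcal D(\psi_j^a)\le\sum_{x\in Q}\psi_j^a(\{x,x+e_1\})+o(1)\le(2\mathsf D(\lambda_j)+o(1))|Q| .$$
The convexity of $\mathcal D$ and Corollary 4.4 now give the second bound in (3.2).

*The terms of degree one.* By the resolvent equation, (4.1) and (4.2), the degree one part of $\lambda_j\psi_j^a$ is, up to a negligible function,
$$-\frac12\sum_{b=(x,y)}\big[\psi_j^a(\{x\})-\psi_j^a(\{y\})\big]\delta_b\omega-\frac12\sum_x\psi_j^a(\{x,x+e_1\})(\omega_{x+e_1}-\omega_x).$$
By (4.12), its average over $j$ has the form
$$-\bar D\sum_{x\in Q}(\omega_{x+e_1}-\omega_x)+\sum_{b\subset\hat Q}\varphi_b\,\delta_b\omega,\qquad\sum_b\varphi_b^2\le R^2 .$$

*The remainder.* Define $\mathcal R_Q$ by (3.3). Up to a negligible function, it is the part of (4.9) of degree at least two, minus $\sum_{x\in Q}\omega_x\omega_x^R$. The latter sum has $L^2$ norm at most one, so it satisfies (3.4). The degree one part of (4.9) has norm at most $n^C\gamma^2$. Hence $\mathcal R_Q=O^*(n^C\gamma^2)$.

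It remains to prove (3.4) for the part of (4.9) of degree at least two. Normalize $\mathcal D_{\hat Q}(v)+R^{-2}\|v\|^2=1$, and put $v^{(x)}(B)=v(B+x)$ for $B\in\mathcal B_2$. Every set has exactly one smallest point. Hence, by (4.1),
$$\sum_{x:\ \operatorname{dist}(x,Q)\le R}\|v^{(x)}\|_{*,R}^2\lesssim1 .$$
If we replace $\psi_j^a$ by the right side of (4.10), Proposition 4.3 gives
$$\Big|\sum_{x\in Q}\frac1K\sum_j\langle\!\langle g_j,v^{(x)}\rangle\!\rangle\Big|\lesssim n^{3/10}R .$$

The error in this replacement is supported on sets of diameter at most $2s_j$ whose smallest point lies in $\partial_j$. By (4.11) and Lemma 4.1, its norm is $O(\ell_j\sqrt{nRs_j})$. Applying (4.7) to each $v^{(x)}$, we bound its contribution by
$$C\lambda_j\cdot\ell_j\sqrt{nRs_j}\cdot s_j\sqrt n=Cn^5\sqrt{Rs_j}\le R .$$
This proves (3.4) and completes the proof. ∎

## Appendix A. General tools

### A.1 Relative entropy inequality

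The following is Yau's inequality [20] with the dissipation retained, as in [7].

**Lemma A.1.** *Let $f_t$ be the density of the process generated by $TL$ on the torus. For every function $X_t$ that is differentiable in time,*
$$\frac d{dt}\{H(f)-E_fX\}\le-T\,E\sum_bc_be^X\big(\nabla_b\sqrt{fe^{-X}}\big)^2+E_f\big[Te^{-X}L^*e^X-\partial_tX\big].$$

*Proof.* With $g=fe^{-X}$, the left side equals $T\,E[e^Xg\,L\log g]-E_f\partial_tX$. Use $g\log(g^b/g)\le\nabla_bg-(\nabla_b\sqrt g)^2$ and $E[e^XLg]=E[gL^*e^X]$. ∎

For the entropy inequality and the other standard properties of entropy used above, see [8, Appendix 1].

### A.2 Flow lemma

Suppose that $h_b$ does not depend on the two spins of $b$. Exchanging them gives
$$E[Fh_b\,\delta_b\omega]=-\tfrac12E[h_b\,\delta_b\omega\,\nabla_bF]. \tag{A.1}$$
For a density $f$, the Cauchy–Schwarz inequality then yields
$$\Big|E_f\sum_bh_b\,\delta_b\omega\Big|^2\lesssim\mathcal D(\sqrt f)\,E_f\sum_bh_b^2. \tag{A.2}$$

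The next lemma is a version of the flow argument of [7].

**Lemma A.2.** *Let $s\le s'$ be powers of two, with $s'<M/2$ if we work on the torus. For every finitely supported real sequence $\beta$,*
$$\sum_x\beta_x\omega_x(\omega_x^s-\omega_x^{s'})=\sum_bh_b\,\delta_b\omega .$$
*Each $h_b$ is linear in $\omega$ and independent of the spins of $b$, and $E\sum_bh_b^2\lesssim\log(2s'/s)\|\beta\|_2^2$. Moreover,*
$$\Big|E_f\sum_x\beta_x\omega_x(\omega_x^s-\omega_x^{s'})\Big|^2\lesssim\mathcal D(\sqrt f)\Big\{\log\frac{2s'}s\,\|\beta\|_2^2+s'^2\|\beta\|_\infty^2H(f)\Big\}. \tag{A.3}$$
*Finally, every function $U$ on $\Box_s$ satisfies*
$$U(e_1)^2\lesssim\log(2s)\sum_{(x,y)\subset\Box_s}[U(x)-U(y)]^2+s^{-2}\sum_{\Box_s}U^2. \tag{A.4}$$

*Proof.* Horizontal and vertical translations carry the uniform measure on $\Box_{2^i}$ to that on $\Box_{2^{i+1}}$. The resulting flow is $O(2^{-i})$ on each bond of the larger square. Adding these flows, we get a flow $\Phi$ from $\Box_s$ to $\Box_{s'}$, of size $O(1/\max(s,|x|))$ on the bonds at $x$. Thus $\|\Phi\|_2^2\lesssim\log(2s'/s)$ and $\|\Phi\|_1\lesssim s'$. The flow that starts from $\Box_1=\{e_1\}$ gives (A.4).

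Take $h_b=\sum_x\beta_x\Phi_{b-x}\omega_x$. It does not involve the spins of $b$, since $0\notin\Box_{s'}$. The map $\omega\mapsto h$ has operator norm $O(s'\|\beta\|_\infty)$. Hence (A.3) follows from (A.2) and Lemma A.3(ii). ∎

### A.3 Concentration inequalities

**Lemma A.3.** *(i) If $F$ is a polynomial of degree $k$ in the spins and $p\ge2$, then $\|F\|_p\le p^{k/2}\|F\|_2$.*

*(ii) Let the variables $\xi_x$ be independent, centred and bounded by $2$ under $\pi$. Let $\mathsf B$ be a matrix with operator norm at most $\mathsf b$. For every probability measure $\mu$,*
$$E_\mu[\xi\cdot\mathsf B\xi]\le E_\pi[\xi\cdot\mathsf B\xi]+C\big(\mathsf b\,H(\mu|\pi)+\mathsf b^{-1}\|\mathsf B\|_{\rm HS}^2\big).$$

Part (i) is Bonami's inequality [13, Chapter 9]. Part (ii) combines the entropy inequality with the Hanson–Wright inequality [16]. The latter bounds the logarithmic Laplace transform of the centred quadratic form by $Ct^2\|\mathsf B\|_{\rm HS}^2$ for $|t|\le c/\mathsf b$.

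### A.4 Poincaré and Hardy inequalities

Let $U$ be a function on $\mathbb H^k$, where $k=1$ or $2$. Let $c(\rho)$ be its mean over $\{\rho/2<|z|\le\rho\}$. Let $\mathcal E(\rho',\rho)$ be the sum of its squared nearest-neighbour differences in $\{\rho'<|z|\le\rho\}$. For $\rho\ge8$ and $0\le\rho'\le\rho/2$, the classical Poincaré inequality on these domains reads
$$\sum_{\rho'<|z|\le\rho}[U(z)-c(\rho)]^2\lesssim\rho^2\,\mathcal E(\rho',\rho). \tag{A.5}$$

**Lemma A.4.** *Let $\mathcal Q=\mathcal E(0,\varrho)+\varrho^{-2}\sum_{|z|\le\varrho}U(z)^2$. Then*
$$c(\rho)^2\lesssim\log(2\varrho/\rho)\,\mathcal Q\qquad(k=1,\ 8\le\rho\le\varrho), \tag{A.6}$$
$$\sum_{|z|\le\varrho}|z|^{-2}U(z)^2\lesssim\mathcal Q\qquad(k=2). \tag{A.7}$$

*Proof.* By (A.5), $|c(\rho)-c(2\rho)|^2\lesssim\rho^{2-2k}\mathcal E(\rho/2,2\rho)$. Also $c(\rho)^2\lesssim\varrho^{2-2k}\mathcal Q$ for $\rho\in[\varrho/2,\varrho]$. For $k=1$, sum over the dyadic scales and apply the Cauchy–Schwarz inequality.

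For $k=2$, the same sum gives
$$\rho|c(\rho)|\lesssim\sum_{i\ge0:\ 2^{i+1}\rho\le\varrho}2^{-i}\,\mathcal E(2^{i-1}\rho,2^{i+1}\rho)^{1/2}+\frac\rho\varrho\,\mathcal Q^{1/2}.$$
Hence the sum of $\rho^2c(\rho)^2$ over $\rho=\varrho,\varrho/2,\dots$ with $\rho\ge8$ is $O(\mathcal Q)$. Together with (A.5), this proves (A.7). ∎
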